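\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\So}{\mathcal{S}_0}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eo}{\mathbf{e}_0}
\newcommand{\eps}{\varepsilon}
\newcommand{\tb}{\widetilde\beta}
\newcommand{\ov}{\overline}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The biaxial torus as a ground state]{The biaxial torus as ground state of a nematic droplet: a first-order transition in the Landau-de Gennes model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider global minimizers of the Landau-de Gennes energy in a three-dimensional ball with radial anchoring, with no norm constraint and no symmetry assumption. At every sufficiently low temperature we determine how radial symmetry is first broken as the droplet grows. Below a critical radius the only minimizer is the radial hedgehog. At the critical radius, where the hedgehog is still strictly stable, a first-order transition takes place. In an interval of radii above it the minimizer is unique up to rotations and is a torus solution: it is axially symmetric, it never vanishes, and it has exactly one disclination line, a circle of half-integer strength.
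\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A nematic liquid crystal filling a ball and anchored along the normal must contain a defect. Since the work of Penzenstadler and Trebin \cite{PT} it has been expected that at low temperature, unless the ball is very small, the defect of least energy is a circular disclination surrounded by biaxial tori. We prove that this configuration is the one which replaces the hedgehog as the ground state. We first recall the model, with the conventions of Dipasquale, Millot and Pisante \cite{DMP2}.

Let $\So$ be the space of real symmetric traceless $3\times3$ matrices, with inner product $A:B=\tr(AB)$. The \emph{signed biaxiality} of $A\neq0$ is
\[
\tb(A):=\sqrt6\,\tr(A^3)/|A|^3\in[-1,1].
\]
It equals $1$ if the smallest eigenvalue is double, and $-1$ if the largest one is. In the latter case the director, i.e., the leading eigendirection, is undefined. The energy of a droplet of radius $R$ is
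\[
\int_{B_R}\frac L2|\nabla\mathbf Q|^2-\frac{a^2}2\tr(\mathbf Q^2)-\frac{b^2}3\tr(\mathbf Q^3)+\frac{c^2}4\big(\tr(\mathbf Q^2)\big)^2\,dx .
\]
Its bulk potential is least on the matrices $s_+(\mathbf n\otimes\mathbf n-\frac13I)$, $\mathbf n\in\bbS^2$, where $s_+=(b^2+\sqrt{b^4+24a^2c^2})/(4c^2)$. We write $\mathbf Q(Rx)=\sqrt{2/3}\,s_+Q(x)$ for $x\in B:=B_1$. Up to constants, the energy becomes
\begin{equation}\label{energy}
F_{\tau,\mu}(Q):=\frac1{4\pi}\int_B\frac12|\nabla Q|^2+\mu\Big[\frac14(1-|Q|^2)^2+\tau\Big(\frac{|Q|^4}{4\sqrt6}-\frac{\tr(Q^3)}3\Big)\Big]dx,
\end{equation}
where
\[
\mu:=\frac{a^2R^2}L,\qquad \tau:=\sqrt{\frac23}\,\frac{b^2s_+}{a^2}.
\]
Thus $\mu$ measures the size of the droplet. The parameter $\tau$ is independent of $R$ and tends to $0$ in the low temperature limit $a^2\to\infty$. \emph{Radial anchoring} means that we minimize over
\[
\mathcal A:=\{Q\in W^{1,2}(B;\So):Q=g\text{ on }\partial B\},\qquad g(x):=\sqrt{\frac32}\Big(\frac{x\otimes x}{|x|^2}-\frac13I\Big).
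\]
The problem is invariant under the action $Q\mapsto GQ(G^{\mathsf t}\,\cdot\,)G^{\mathsf t}$ of $G\in{\rm O}(3)$. Among maps fixed by the whole group there is a unique minimizer \cite{La}, the \emph{radial hedgehog} $H=h(|x|)g$, which vanishes at the origin. Maps fixed by the rotations about the $x_3$-axis are called \emph{$\bbS^1$-equivariant}. We set $\eo:=g(e_3)$.

Numerical simulations \cite{SKH,MG,KV,HQZ} support the picture of \cite{PT}. In particular, Mkaddem and Gartland \cite{MG} found a first-order transition from the hedgehog to the ring, together with a competing ``split core'' solution which has two zeros on the axis. It is known that the hedgehog is the unique minimizer in small balls, and that it is unstable in large balls at low temperature \cite{GM,Ma,INSZ1}. The absence of zeros and the topology of the biaxiality sets of minimizers were studied in asymptotic regimes in \cite{CL,HMP,DMP1}. These results give neither the symmetry of a nonradial minimizer nor the number of its disclinations. Under an axial symmetry ansatz, solutions with a ring were constructed by Yu \cite{Yu} and Tai and Yu \cite{TY}, without excluding further defects. Under the Lyuksyutov constraint $|Q|=1$, smooth equivariant minimizers, or \emph{torus solutions}, were obtained in \cite{DMP2,DMP3} by deforming the boundary datum or the domain. The uniqueness of their disclination line was left open in \cite{DMP2}.

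The closest result is a recent theorem of Di Fratta, Slastikov and Zarnescu \cite{DSZ}. They consider the Dirichlet integral on $\{Q\in\mathcal A:|Q|=1\}$, which formally corresponds to $\tau=0$ and $\mu=\infty$. They prove, with computer assistance, that its minimizer is axially symmetric and unique up to rotations, and they pose the case of the full Landau-de Gennes functional as an open problem. Our first theorem solves this problem at low temperature, for all radii up to a value beyond the symmetry breaking threshold.

\begin{theorem}\label{thm1}
There exist $\tau_0>0$ and $\mu^*<13.75$ such that, for every $\tau\in[0,\tau_0]$, there is $\mu_*=\mu_*(\tau)\in(\pi^2,\mu^*)$ with the following properties.
\begin{enumerate}
\item If $0<\mu<\mu_*$, then $H$ is the only minimizer of $F_{\tau,\mu}$ over $\mathcal A$.
\item If $\mu_*\le\mu\le\mu^*$, then $F_{\tau,\mu}$ has a minimizer $T\neq H$ over $\mathcal A$ which is $\bbS^1$-equivariant. For $\mu>\mu_*$ the minimizers are exactly the rotated copies of $T$. For $\mu=\mu_*$ they are these copies and $H$.
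\item At $\mu=\mu_*$ the second variation at $H$ is positive definite.
\end{enumerate}
\end{theorem}

The ground state therefore jumps at a radius between $\pi\sqrt L/|a|$ and $3.71\sqrt L/|a|$, and the hedgehog survives as a metastable state slightly beyond it. For $\mu_*<\mu\le\mu^*$ the map $T$ is also the only minimizer in the $\bbS^1$-equivariant class. The second theorem shows that $T$ is a torus solution and not a split core.

\begin{theorem}\label{thm2}
Let $T$ be as in Theorem \ref{thm1}.
\begin{enumerate}
\item $T$ is smooth and nowhere zero in $\ov B$. It is fixed by every $G\in{\rm O}(3)$ preserving the $x_3$-axis. The function $\beta:=\tb\circ T$ equals $1$ on $\partial B$ and on the axis.
\item The set $\{\beta=-1\}$ is exactly one circle, centered at the origin and contained in $\{x_3=0\}$. The director turns by $\pi$ along a small loop around it.
\item For every regular value $\beta_0\in(-1,1)$, the surface $\{\beta=\beta_0\}$ is a finite union of tori of revolution. For $\beta_0$ close to $-1$ it is a single torus, and these tori foliate a punctured neighborhood of the circle.
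\end{enumerate}
\end{theorem}

The numbers $\tau_0$ and $\mu^*-\mu_*$ are not explicit, and large droplets are not covered; see Section \ref{sec:final}.

Let us describe the proof, whose main part concerns $\tau=0$. Since the minimizer jumps, it cannot be reached by local bifurcation from $H$. We show instead that the jump is short. The hedgehog loses stability along a five-dimensional family $\{Y_M\}_{M\in\So}$ of perturbations, of the three-component type used in \cite{GM,INSZ1}. The maximum principle orders the three components. This shows that the cubic part of the energy favors $\tb(M)=1$ over $\tb(M)=-1$, that is, the ring over the split core, although the potential has no cubic term when $\tau=0$. It also shows that this cubic part is small (Section \ref{sec:mode}). A lower bound for the energy, obtained by duality, then places every minimizer near $H+tY_M$ with $|M|=1$ and $t<0.09$ (Section \ref{sec:loc}). There the cubic and quartic terms both stabilize the direction generated by rotating about the leading eigenvector of $M$. Rotations cost no energy, so this rotation must fix the minimizer (Section \ref{sec:sym}). The disclination is located in Section \ref{sec:top}, where we also pass to $\tau>0$ by nondegeneracy.

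The idea of selecting the axis through a weighted moment comes from \cite{DSZ}, and identity \eqref{P} below is the one exploited in \cite{INSZ2}. Our argument needs explicit constants, but the only numerical input is a short list of elementary one-dimensional integrals and the first Dirichlet eigenvalues of the ball.

\section{Auxiliary results for the radial hedgehog}

In this section we fix the notation, bound the hedgehog profile, and compute some spherical averages. Until Section \ref{sec:proof} we assume that $\tau=0$ and $0\le\mu\le13.75$, and we write $F=F_{0,\mu}$.

\subsection{Notation and convexity}
We put $r=|x|$, $s=r^2$, and $\int f:=\frac1{4\pi}\int_Bf\,dx$, which is $\int_0^1f\,r^2dr$ for radial $f$. The corresponding $L^2$ norm and product are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. The mean of $f$ over the sphere of radius $r$ is $\ov f(r)$. For $Z\in W^{1,2}_0(B;\So)$, the Dirichlet eigenvalues of the ball give
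\begin{equation}\label{poincare}
\|\nabla Z\|^2\ge\Lambda\|Z\|^2,\qquad
\Lambda=\begin{cases}\pi^2&\text{in general},\\ 20&\text{if }\ov Z=0,\\ 33.2&\text{if $\ov Z=0$ and $Z(-x)=Z(x)$}.\end{cases}
\end{equation}
Critical points of $F$ in $\mathcal A$ are smooth in $\ov B$, satisfy $|Q|\le1$, and solve
\begin{equation}\label{EL}
-\Delta Q=\mu f(Q),\qquad f(Q):=(1-|Q|^2)Q.
\end{equation}
At every $Q\in\mathcal A$,
\begin{equation}\label{hess}
D^2F(Q)[Z]=\int|\nabla Z|^2-\mu(1-|Q|^2)|Z|^2+2\mu(Q:Z)^2\ \ge\ \|\nabla Z\|^2-\mu\|Z\|^2 .
\end{equation}
For $\mu\le\pi^2$ this form is positive definite, so $H$ is the only critical point. By \eqref{poincare}, $F$ is always strictly convex in odd directions. Comparing $Q(x)$ with $Q(-x)$, we see that \emph{every critical point is even}. So is every element of the kernel of the second variation at a critical point.

Set $q:=D^2F(H)$ and $q_0(X):=\int|\nabla X|^2-\mu(1-h^2)|X|^2$. For $X\in W^{1,2}_0(B;\So)$,
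\begin{equation}\label{P}
\begin{aligned}
P(X):=F(H+X)-F(H)&=\frac12q_0(X)+\frac\mu4\big\|2H:X+|X|^2\big\|^2\\
&=\frac12q(X)+\mu\int(H:X)|X|^2+\frac\mu4\int|X|^4 .
\end{aligned}
\end{equation}
The $L^2$-gradients of the last two terms are $\mu\,\cC(X)$ and $\mu\,\cN(X)$, where
\[
\cC(X):=|X|^2H+2(H:X)X,\qquad\cN(X):=|X|^2X.
\]

\subsection{Bounds on the profile}
The profile is the positive solution of $L_2h=0$, $h(0)=0$, $h(1)=1$, where
\[
L_\ell:=-\partial_r^2-\frac2r\partial_r+\frac{\ell(\ell+1)}{s}-\mu(1-h^2).
\]
With $y:=1-s$, define
\[
\hat k:=1+0.35y+0.5y^2+0.3y^3,\qquad\hat h:=s\hat k.
\]

\begin{lemma}\label{lem:h}
We have $s\le h\le\hat h\le9s/(4+5s)$. In particular,
\begin{equation}\label{hbounds}
h^2\le\tfrac{81}{80}s,\qquad h^2\le s(0.51+s),\qquad1-h\ge\tfrac49(1-s).
\end{equation}
Moreover, $h$ is increasing, $rh'/h\ge2-2.1s$, and the zeroth order coefficient of $L_\ell$ is positive for $\ell\ge2$.
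\end{lemma}

\begin{proof}
The function $k=h/s$ is a radial solution of $-\Delta_7k=\mu k(1-s^2k^2)$ in the unit ball of $\R^7$, with boundary value $1$. The right-hand side divided by $k$ decreases in $k$. Hence positive subsolutions lie below positive supersolutions with the same boundary values \cite{BO}. The constant $1$ is a subsolution.

Since $9-(4+5s)\hat k=(1-s)(0.4-1.35s+4.3s^2-1.5s^3)\ge0$, we have $\hat h\le9s/(4+5s)\le1$. So $\hat k$ is a supersolution provided $\mathcal R:=-\Delta_7\hat k-14\hat k(1-\hat h^2)\ge0$. For $s\le\frac14$ we have $\hat k^3\ge4.66$, whence
\[
\mathcal R=1.4-18.9s+0.2s^2+4.2s^3+14s^2\hat k^3\ge1.4-18.9s+65s^2>0 .
\]
For $y\le\frac34$ we expand in $y$:
\begin{multline*}
\mathcal R=0.9-7.4y+23.545y^2-13.88975y^3-7.763y^4\\
+y^5(1.93375-3.8045y+2.4115y^2)+y^8(2.884+1.071y+1.134y^2+0.378y^3).
\end{multline*}
The second line is nonnegative, so $\mathcal R\ge0.9-7.4y+23.5y^2-14y^3-8y^4$. On $[0,0.4]$ this quartic is at least $0.9-7.4y+16y^2>0$. On $[0.4,0.75]$ it is concave and positive at both ends. Thus $h\le\hat h$, and \eqref{hbounds} follows from $h\le9s/(4+5s)$.

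Next, $\mu s(1-h^2)\le14s(1-s^2)<6$. This gives the claim on $L_\ell$, and also $(r^2h')'>0$. Finally, $\tilde k=e^{-1.05s}$ satisfies
\[
-\Delta_7\tilde k/\tilde k=14.7-4.41s\ge14(1-s^2)\ge-\Delta_7k/k.
\]
By Sturm comparison $k/\tilde k$ is nondecreasing, which means $rh'/h\ge2-2.1s$.
\end{proof}

Let $\psi:=y+2y^3$. The integrals $I_i=\int y^i$ satisfy $I_0=\frac13$ and $I_i=\frac{2i}{2i+3}I_{i-1}$. They give, to the digits shown, $\|\psi\|^2=0.314885$, $\|\psi'\|^2=3.24662$ and $\|\hat h\psi\|^2=0.056176$. Since $\ov{(g:M)^2}=\frac15$ for $|M|=1$, we get
\begin{equation}\label{test}
q(\psi M)=\int\psi'^2-\mu\psi^2+\tfrac75\mu h^2\psi^2\le\big(10.311-\tfrac34\mu\big)\|\psi\|^2 .
\end{equation}
This is negative at $\mu=13.75$. The lowest eigenvalue of $q$ is continuous in $\mu$, so it has a first zero
\[
\mu_c\in(\pi^2,13.75).
\]

\subsection{Decomposition of $\So$ along the hedgehog}
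For $x\ne0$, the rotations about the line $\R x$ split $\So$ into three invariant subspaces, of dimensions $1,2,2$, on which they act with degrees $0,1,2$ (see \cite[Section 2.1]{DMP2}). Let $\Pi_0,\Pi_1,\Pi_2$ be the orthogonal projections onto them, so that $\Pi_0M=(g:M)g$. Put
\[
K_2:=2\Pi_0+\Pi_1-2\Pi_2,\qquad K_4:=6\Pi_0-4\Pi_1+\Pi_2 .
\]
For constant $M$, the entries of $K_\ell M$ are spherical harmonics of degree $\ell$, and $\Pi_0=\frac15{\rm Id}+\frac17K_2+\frac3{35}K_4$. We consider fields with radial coefficients of the form
\begin{equation}\label{Y}
Y_M=\sum_{i=0}^2v_i\,\Pi_iM=mM-\tfrac17y_2K_2M-\tfrac3{35}y_4K_4M .
\end{equation}
Thus $\ov{Y_M}=mM$ with $m=\frac15(v_0+2v_1+2v_2)$, and
\begin{equation}\label{v}
\begin{gathered}
v_0=m-\tfrac27y_2-\tfrac{18}{35}y_4,\qquad v_2=m+\tfrac27y_2-\tfrac3{35}y_4,\\
v_1-v_0=\tfrac17y_2+\tfrac67y_4,\qquad v_2-v_1=\tfrac37(y_2-y_4),\qquad 2v_2-v_0-v_1=y_2 .
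\end{gathered}
\end{equation}

\begin{lemma}\label{lem:av}
Let $|M|=1$, $Y=Y_M$, $d_i:=v_i^2$, $D:=2d_2-d_0-d_1$ and $S:=3d_0+2d_1+2d_2$. Then $\ov{|\Pi_iM|^2}=\frac15,\frac25,\frac25$ for $i=0,1,2$, and
\begin{gather*}
\ov{|\nabla_{\bbS^2}Y|^2}=\tfrac{12}5(v_0-v_1)^2+\tfrac85(v_1-v_2)^2,\qquad\ov{g:Y}=0,\\
\ov{(g:Y)|Y|^2}=-\tfrac2{35}\tb(M)\,v_0D,\qquad\ov{(g:Y)^2|Y|^2}=\tfrac1{35}d_0S,\\
\ov{(g:Y)|Y|^4}=-\tfrac4{385}\tb(M)\,v_0\big[SD+2(2d_2^2-d_0^2-d_1^2)\big].
\end{gather*}
\end{lemma}

\begin{proof}
Each mean is an invariant homogeneous polynomial in $M$ of degree at most five. It is therefore a multiple of $|M|^2$, $\tr M^3$, $|M|^4$ or $|M|^2\tr M^3$, and it suffices to take $M=\eo$. With $z=x_3/r$ we have $g:\eo=\frac12(3z^2-1)$, $|\Pi_1\eo|^2=3z^2(1-z^2)$ and $|\Pi_2\eo|^2=\frac34(1-z^2)^2$, and we integrate over $z\in(0,1)$. The formula for the gradient follows from the second expression in \eqref{Y}.
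\end{proof}

\section{The destabilizing perturbations}\label{sec:mode}

We now construct the perturbations along which $H$ loses stability and describe their shape. From here until Section \ref{sec:proof} we fix $\mu\in[\pi^2,\mu_c]$, so that $q\ge0$.

\subsection{Construction and pointwise bounds}
Let $\eps\ge0$ be the minimum of $q(Y_M)/\|m\|^2$ over the fields \eqref{Y} in $W^{1,2}_0$ with $m\not\equiv0$, where $|M|=1$. It does not depend on $M$, and it is attained by \eqref{poincare}. By Lemma \ref{lem:av}, replacing $v_i$ with $|v_i|$ neither increases $q$ nor decreases $\|m\|$. We may thus fix a minimizer with all $v_i\ge0$. From now on $Y_M$ denotes the field \eqref{Y} with these coefficients, for any $M\in\So$. The Euler-Lagrange equations are
\begin{equation}\label{ode}
L_0m+\tfrac25\mu h^2v_0=\eps m,\qquad L_2y_2=L_4y_4=2\mu h^2v_0 .
\end{equation}
Equivalently, for the bilinear form of $q$,
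\begin{equation}\label{weak}
q(Y_M,Z)=\eps\langle mM,Z\rangle\qquad\text{for all }Z\in W^{1,2}_0(B;\So).
\end{equation}
In particular $Y_M$ is smooth. The maximum principle gives $y_2,y_4\ge0$, hence $0\le v_0\le m$. The first equation in \eqref{ode} then shows that $m>0$ in $[0,1)$, and we normalize $m(0)=1$. That equation reads
\begin{equation}\label{meq}
-\Delta m=(\nu-V)m,\qquad\mu h^2\le V\le\tfrac75\mu h^2,\qquad\nu:=\mu+\eps\le10.311+\tfrac\mu4<13.75,
\end{equation}
where the bound on $\nu$ comes from \eqref{test}. We compare $m$ with
\[
\varphi(r):=\frac{\sin\pi r}{\pi r}\qquad\text{and}\qquad j(r):=\varphi(r/\rho_0)\mathbf 1_{\{r<\rho_0\}},\quad\rho_0:=\frac{\pi}{\sqrt{13.75}}.
\]

\begin{lemma}\label{lem:shape}
The ratios $m/\varphi$ and $j/m$ are nonincreasing. In $(0,1)$,
\begin{gather*}
0<y_4<y_2\le1.4\,sm,\qquad y_4\le0.6\,sm,\\
0\le v_0<v_1<v_2\le(1+0.4s)m\le1-s,\qquad v_0v_2\le m^2 .
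\end{gather*}
\end{lemma}

\begin{proof}
The claim on $j/m$ follows from \eqref{meq} by Sturm comparison. For $m/\varphi$, consider
\[
W(r):=r^2(m\varphi'-m'\varphi)=\int_0^r(\nu-\pi^2-V)\,m\varphi\,\rho^2d\rho .
\]
Since $W(1)=0$, we have $\nu>\pi^2$, and so $W>0$ for small $r>0$. Suppose that $W$ has a first positive zero $r_0<1$. Then $\nu-\pi^2$ is the mean of $V$ for the measure $m\varphi\,r^2dr$, both on $(0,r_0)$ and on $(r_0,1)$. The second fact gives
\[
\mu h(r_0)^2\le\nu-\pi^2\le0.3\mu,
\]
whence $r_0^2\le0.55$. By Lemma \ref{lem:h}, $h(r)^2\le h(r_0)^2(r/r_0)^{1.6}$ on $(0,r_0)$. As $m\varphi$ decreases there, the mean of $V$ on $(0,r_0)$ is at most $\frac75\cdot\frac3{4.6}\,\mu h(r_0)^2<\mu h(r_0)^2$. This is a contradiction, so $W\ge0$.

We have $v_0\not\equiv0$, since otherwise $y_2=y_4=m=0$. Also $L_2(y_2-y_4)=14y_4/s$. The strong maximum principle gives $0<y_4<y_2$, and \eqref{v} gives $v_0<v_1<v_2$ and $v_0v_2\le m^2$. From $W\ge0$ and the product formula for the sine,
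\[
-\frac{m'}{rm}\ge\sum_{i\ge1}\frac2{i^2-s}\ge\frac2{1-s}+1.289 .
\]
For $\ell=2,4$ put $\widetilde L_\ell:=L_\ell+\frac25\mu h^2$. By \eqref{ode} and \eqref{v},
\[
\widetilde L_\ell(sm)\ge sm\Big(\frac8{1-s}+5.15+\frac{\ell(\ell+1)-6}s\Big),\qquad
\widetilde L_\ell y_\ell=2\mu h^2\big(v_0+\tfrac15y_\ell\big)\le27.5\,h^2m .
\]
On $(0,1)$ we have
\[
1.4\Big(\frac8{1-s}+5.15\Big)\ge27.5(0.51+s),\qquad0.6\Big(\frac8{1-s}+5.15+\frac{14}s\Big)\ge27.5\cdot\frac{81}{80}.
\]
So \eqref{hbounds} and the maximum principle give the upper bounds on $y_2$ and $y_4$. The bounds on $v_2$ follow from \eqref{v} and $m\le\varphi\le(1-s)e^{-0.64s}$.
\end{proof}

For $|M|=1$ we record the consequences
\begin{equation}\label{sup}
|Y_M|\le1-s,\qquad h|Y_M|\le0.39,\qquad hm\le0.3203,\qquad1-2.3s\le m\le1 .
\end{equation}

\subsection{Integral bounds}
Integration by parts gives
\[
\int\varphi^4=\pi^{-3}\big({\rm Si}(2\pi)-\tfrac12{\rm Si}(4\pi)\big)=0.021675\ldots,\qquad\int\varphi^2=\frac1{2\pi^2},
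\]
and the following values, to the digits shown:
\[
\begin{array}{c|cccc}
p&s&s^2&s^3&\hat h^2\\ \hline
\int p\,\varphi^4\big/\int\varphi^4&0.1776&0.04796&0.01662&0.117
\end{array}
\]
Set $n:=\|m^2\|$, so that $n\le\|m\|$ and $n\le0.1473$.

\begin{lemma}\label{lem:m}
We have $\|m\|^2\ge0.0308$, $n\le3.73\|m\|^2$, and
\[
\int h^2m^4\le0.12n^2,\quad\int s^2m^4\le0.048n^2,\quad\int h^2s^2m^4\le0.017n^2,\quad\int m^6\le0.69n^2 .
\]
\end{lemma}

\begin{proof}
Since $m/\varphi$ is nonincreasing, the mean of an increasing function with weight $m^4$ is at most its mean with weight $\varphi^4$. With the table and \eqref{hbounds}, this gives the first three integral bounds. Likewise, since $j/m$ is nonincreasing,
\[
\frac{\int m^6}{n^2}\le\frac{\int\varphi^2m^4}{\int m^4}\le\frac{\int\varphi^2j^4}{\int j^4}\le1-\frac{\pi^2}3\rho_0^2\cdot0.1775+\frac{2\pi^4}{45}\rho_0^4\cdot0.048<0.69 .
\]
Next, $\|m\|^2\ge\|j\|^2=\rho_0/27.5\ge0.0308$. For the remaining bound we use Chiti's crossing argument \cite{Ch}. Choose $\kappa>0$ with $\|\kappa j\|=\|m\|$. The function $\kappa^2j^2-m^2$ has integral zero and changes sign once, from positive to negative, while $\kappa^2j^2+m^2$ decreases. Hence $\int m^4\le\kappa^4\int j^4$, and
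\[
n/\|m\|^2\le\rho_0^{-3/2}\|\varphi^2\|/\|\varphi\|^2<3.73.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:Y}
There is a constant $c_3\in(0,0.049)$ such that
\begin{equation}\label{cubic}
\int(H:Y_M)|Y_M|^2=-\tfrac14c_3n^2\sqrt6\,\tr(M^3)\qquad\text{for all }M\in\So .
\end{equation}
If $M,E\in\So$ are orthonormal, then $\ov{(g:Y_M)^2|Y_M|^2}\le\frac15m^4$ and
\begin{gather}
n\le\big\||Y_M|^2\big\|\le1.03n,\qquad\|\cC(Y_M)\|^2\le0.332n^2,\qquad\big\||Y_M||Y_E|\big\|\ge0.99n,\label{Y1}\\
\|Y_M:Y_E\|\le0.21n,\qquad\|h\,Y_M:Y_E\|\le0.122n,\qquad\|(H:Y_M)Y_E\|\le0.155n.\label{Y2}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:av}, \eqref{cubic} holds with $c_3=\frac8{35}n^{-2}\int hv_0D>0$. Since $v_0D\le2v_0v_2y_2\le2.8\,sm^4$, the Cauchy-Schwarz inequality gives $c_3\le0.64\sqrt{0.12\cdot0.048}<0.049$. The next claim follows from $v_0v_i\le m^2$.

Put $\delta_i:=v_i-m\in[-m,0.4m]$. By \eqref{Y} and Lemma \ref{lem:shape},
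\begin{equation}\label{var}
\ov{|Y_M-mM|^2}=\tfrac15(\delta_0^2+2\delta_1^2+2\delta_2^2)=\tfrac2{35}y_2^2+\tfrac{18}{175}y_4^2\le0.15\,s^2m^2 .
\end{equation}
We have $\delta_0+2\delta_1+2\delta_2=0$ and $v_i^4\le m^4+4m^3\delta_i+7.76\,m^2\delta_i^2$. So Jensen's inequality gives
\[
m^4\le\ov{|Y_M|^4}\le\tfrac15(v_0^4+2v_1^4+2v_2^4)\le(1+1.17s^2)m^4 .
\]
This proves the first bound in \eqref{Y1}, and also $\int h^2|Y_M|^4\le0.14n^2$. The second follows from $|\cC(Y)|^2=h^2|Y|^4+8(H:Y)^2|Y|^2$. For the third, \eqref{var} gives
\[
\ov{|Y_M||Y_E|}\ge\ov{(Y_M:M)(Y_E:E)}\ge(1-0.15s^2)m^2,
\]
and we integrate against $m^2$.

Finally, $Y_M:Y_E=E:\sum_i(v_i^2-m^2)\Pi_iM$, so $\ov{(Y_M:Y_E)^2}\le2.4^2\cdot0.15\,s^2m^4$. Also $|(H:Y_M)Y_E|\le hm^2|g:M|$. Now \eqref{Y2} follows from Lemma \ref{lem:m}.
\end{proof}

\section{Localization of minimizers}\label{sec:loc}

The purpose of this section is to show that all global minimizers lie close to the hedgehog, in a neighborhood of explicit size. Let
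\[
\cZ:=\Big\{\zeta\in W^{1,2}_0(B;\So):\zeta\text{ is even and }\int m\zeta=0\Big\}.
\]
The \emph{moment} of a field $X$ is the matrix $\|m\|^{-2}\int mX\in\So$. The moment of $Y_M$ is $M$, and that of $H$ is zero. Every even $X\in W^{1,2}_0$ with moment $M$ belongs to $Y_M+\cZ$, and $q(Y_M,\zeta)=0$ for $\zeta\in\cZ$ by \eqref{weak}.

The first two radial Dirichlet eigenvalues are $\pi^2$ and $4\pi^2$. Hence the Rayleigh quotients of two orthogonal radial functions add up to at least $5\pi^2$. That of $m$ is at most $13.75$ by \eqref{meq}, and $5\pi^2-13.75>33.2$. Together with \eqref{poincare} and \eqref{hess}, this gives, for all $\zeta\in\cZ$ and $Q\in\mathcal A$,
\begin{equation}\label{gap}
\|\nabla\zeta\|^2\ge33.2\|\zeta\|^2,\qquad D^2F(Q)[\zeta]\ge\gamma\|\zeta\|^2,\qquad\gamma:=19.45,\qquad\frac\mu\gamma\le0.707 .
\end{equation}

\subsection{The size of the moment}

\begin{proposition}\label{prop:loc}
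Let $X\in W^{1,2}_0(B;\So)$ be even, with $X\ne0$ and $P(X)\le0$. Then its moment is $tM$ with $|M|=1$ and
\begin{equation}\label{loc}
0<t<0.09,\qquad c_3\tb(M)\ge0.55\,t,\qquad\eps\|m\|^2\le0.025\,\mu n^2t .
\end{equation}
\end{proposition}

\begin{proof}
Write $X=Y+\zeta$ with $Y=tY_M$, $t\ge0$, $|M|=1$ and $\zeta\in\cZ$. By \eqref{gap}, $t>0$. For every bounded function $w$, identity \eqref{P} and the inequality $\xi^2\ge2w\xi-w^2$ give
\begin{equation}\label{dual}
P(X)\ge\frac12q_0(X)+\frac\mu2\int w\,\big(2H:X+|X|^2\big)-\frac\mu4\|w\|^2 .
\end{equation}
We use this three times.

\emph{Step 1: a rough bound.} Take $w=(0.44-h^2)_+$, so that $\mu(1-h^2-w)\le7.7$. Put $X'=X-\ov X$. Since $\langle wH,\ov X\rangle=0$, \eqref{dual} and \eqref{poincare} give
\[
0\ge(\pi^2-7.7)\|\ov X\|^2+25.5\|X'\|^2-2\mu\|wh\|\|X'\|-\frac\mu2\|w\|^2 .
\]
We minimize in $\|X'\|$. The function $\xi\mapsto(0.44-\xi)_+^2(1+1.08\xi)$ is nonincreasing for $\xi\ge0$, and $h^2\ge r^4$. Therefore
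\[
(\pi^2-7.7)\|\ov X\|^2\le\frac\mu2\int w^2(1+1.08h^2)\le6.875\cdot\frac{32}{231}\,0.44^{11/4}\Big(1+\frac{1.08\cdot0.44}5\Big)<0.1091 .
\]
As $t\|m\|\le\|\ov X\|$ and $\|m\|^2\ge0.0308$, we obtain $t\le1.28$.

\emph{Step 2: a lower bound in terms of $t$.} Take $w=2H:Y+\omega$, where $\omega=\sigma t^2m^2$ and $0<\sigma\le1$. Since $q(Y,\zeta)=0$, inequality \eqref{dual} becomes
\begin{multline*}
P(X)\ge\frac12q(Y)+\mu\int(H:Y)|Y|^2+\frac\mu4\int\big(2\omega|Y|^2-\omega^2\big)\\
+\mu\langle\omega H+wY,\zeta\rangle+\frac12\int|\nabla\zeta|^2-\mu(1-h^2-w)|\zeta|^2 .
\end{multline*}
Here $h^2+w\ge h^2-2thm+\sigma t^2m^2\ge-2(1-\sqrt\sigma)\,thm$. By \eqref{gap} and \eqref{sup}, the second line is at least $-\frac\mu4\Gamma\|\omega H+wY\|^2$ whenever
\begin{equation}\label{Gamma}
\Gamma\big(\gamma-27.5\cdot0.3203\,(1-\sqrt\sigma)\,t\big)\ge27.5,\qquad\Gamma>0 .
\end{equation}
Using $\ov{H:Y}=0$ and Lemmas \ref{lem:av} and \ref{lem:Y},
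\begin{align*}
\ov{|\omega H+wY|^2}&=\omega^2h^2+4\omega\ov{(H:Y)^2}+4\ov{(H:Y)^2|Y|^2}+4\omega\ov{(H:Y)|Y|^2}+\omega^2\ov{|Y|^2}\\
&\le\big(\sigma^2+\tfrac45\sigma+\tfrac45\big)t^4h^2m^4+4\omega\ov{(H:Y)|Y|^2}+\omega^2\ov{|Y|^2}.
\end{align*}
Assume also that $\Gamma\sigma t^2\le2$. Then $(2\omega-\Gamma\omega^2)\ov{|Y|^2}\ge(2\omega-\Gamma\omega^2)t^2m^2$, and Lemma \ref{lem:m} yields
\begin{equation}\label{key}
0\ge\frac4\mu P(X)\ge\frac2\mu\eps t^2\|m\|^2+4\int(1-\Gamma\omega)(H:Y)|Y|^2+Kn^2t^4,
\end{equation}
where
\[
K:=2\sigma-\sigma^2-\Gamma\big[0.12\big(\sigma^2+\tfrac45\sigma+\tfrac45\big)+0.69\,\sigma^2t^2\big].
\]
The mean $\ov{(H:Y)|Y|^2}$ has the sign of $-\tb(M)$ at every radius, and $|1-\Gamma\omega|\le1$. So the middle term in \eqref{key} is at least $-c_3n^2t^3$, and $tK<0.049$.

\emph{Step 3: conclusion.} For $t\le1.28$, the choice $\sigma=\frac13$, $\Gamma=1.88$ satisfies both conditions of Step 2. It gives
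\[
t\,(0.289-0.145t^2)<0.049 .
\]
The left-hand side is concave and exceeds $0.056$ at $t=0.2$ and at $t=1.28$. Hence $t<0.2$. Now we may choose $\sigma=1$, $\Gamma=1.414$, for which $K\ge0.5588-t^2$. This forces $t<0.09$, and then $K\ge0.55$. Since now $0<1-\Gamma\omega\le1$, the other two claims in \eqref{loc} follow from \eqref{key}.
\end{proof}

\subsection{The remainder}

\begin{lemma}\label{lem:zeta}
Let $Q=H+X\ne H$ be a minimizer of $F$. Write $X=Y+\zeta$, with $Y=tY_M$ as in Proposition \ref{prop:loc}. Then
\begin{equation}\label{zeta}
\|\zeta\|\le0.413\,nt^2,\qquad|\zeta|\le1.7t^2\le0.153\,t,\qquad|\Delta\zeta|\le65t^2,\qquad|X|\le0.105 .
\end{equation}
Moreover, for $0\le\vartheta\le2$,
\begin{equation}\label{strict}
\frac{2\mu}\gamma\|\cC(X)+\vartheta\cN(X)\|^2<\int|X|^4 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\tb(M)>0$, Lemmas \ref{lem:av} and \ref{lem:shape} give $\langle\cC(Y),\cN(Y)\rangle=3\int(H:Y)|Y|^4\le0$. Also $\|\cN(Y)\|\le1.03nt^3\le0.093nt^2$. With \eqref{Y1} we get
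\begin{equation}\label{source}
\|\cC(Y)+\cN(Y)\|\le0.584\,nt^2,\qquad\|\cC(Y)+\vartheta\cN(Y)\|\le0.606\,nt^2 .
\end{equation}
As $DP(X)=0$, \eqref{gap} gives
\[
\gamma\|\zeta\|^2\le\big(DP(X)-DP(Y)\big)\zeta=-\mu\langle\cC(Y)+\cN(Y),\zeta\rangle,
\]
whence $\|\zeta\|\le0.413nt^2$. By \eqref{EL} and \eqref{weak},
\[
-\Delta\zeta=\mu\big(f(Q)-f(H+Y)\big)-\mu\big(\cC(Y)+\cN(Y)\big)-\eps t\,mM .
\]
We have $|H+Y|\le1$ by \eqref{hbounds} and \eqref{sup}, and $f$ is $2$-Lipschitz on the unit ball of $\So$. Using \eqref{loc} and $n\le\|m\|$,
\[
\|\Delta\zeta\|\le(0.826+0.584+0.025)\,\mu nt^2\le2.91t^2 .
\]
By Talenti's comparison theorem \cite{Ta}, $\sup|\zeta|$ is at most the value at the origin of the Dirichlet potential in $B$ of the symmetric decreasing rearrangement of $|\Delta\zeta|$. Hence
\[
\sup|\zeta|\le\|r^{-1}-1\|\,\|\Delta\zeta\|=3^{-1/2}\|\Delta\zeta\|\le1.7t^2.
\]
The equation and \eqref{sup} then give $|\Delta\zeta|\le(3.4+1.17+0.09+0.025)\mu t^2\le65t^2$. This proves \eqref{zeta}.

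Next, $|D\cC(A)A'|\le6h|A||A'|$. Therefore
\[
|\cC(X)-\cC(Y)|\le6h\,|Y+\tfrac12\zeta|\,|\zeta|\le2.8\,t|\zeta|,\qquad|\cN(X)-\cN(Y)|\le3(0.105)^2|\zeta| .
\]
With \eqref{source}, this gives $\|\cC(X)+\vartheta\cN(X)\|\le0.74nt^2$. On the other hand,
\[
\big\||X|^2\big\|\ge\big\||Y|^2\big\|-2t\|\zeta\|\ge0.92nt^2.
\]
Since $1.414\cdot0.74^2<0.92^2$, we obtain \eqref{strict}.
\end{proof}

\section{Axial symmetry and uniqueness}\label{sec:sym}

We now classify the minimizers other than $H$. We shall use the following consequence of \eqref{gap}. If $Z\in W^{1,2}_0$ and $\Theta\in L^2$ satisfy $D^2F(Q)(Z,\eta)=\mu\langle\Theta,\eta\rangle$ for all $\eta\in\cZ$, then
\begin{equation}\label{schur}
D^2F(Q)[Z+\eta]\ge D^2F(Q)[Z]-\frac{\mu^2}\gamma\|\Theta\|^2\qquad\text{for all }\eta\in\cZ .
\end{equation}

\subsection{Axial symmetry}
Let $E:=(e_1\otimes e_2+e_2\otimes e_1)/\sqrt2$.

\begin{proposition}\label{prop:axial}
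Let $Q\ne H$ be a minimizer of $F$, rotated so that its moment $tM$ is diagonal with largest entry $tM_{33}$. Then $D^2F(Q)$ is positive definite on $\R Y_E\oplus\cZ$. As a consequence, $Q$ is $\bbS^1$-equivariant and $M=\eo$.
\end{proposition}

\begin{proof}
With the notation of Lemma \ref{lem:zeta},
\[
D^2F(Q)[Y_E]=q(Y_E)+2\mu\langle Y+\zeta,\cC(Y_E)\rangle+\mu\int|X|^2|Y_E|^2+2(X:Y_E)^2 .
\]
We have $\tr(ME^2)=-\frac12M_{33}$. Since $\tb(M)>0$, there is $\alpha\in[0,\pi/6)$ such that $M_{33}=\sqrt{2/3}\cos\alpha$ and $\tb(M)=\cos3\alpha\le\cos\alpha$. Differentiating \eqref{cubic} twice in the direction $E$ and using \eqref{loc}, we find
\[
2\langle Y,\cC(Y_E)\rangle=\tfrac32c_3n^2t\cos\alpha\ge0.825\,n^2t^2 .
\]
By \eqref{Y1} and \eqref{zeta}, $2|\langle\zeta,\cC(Y_E)\rangle|\le0.477n^2t^2$ and
\[
0.95\,nt\le\big\||X||Y_E|\big\|\le1.07\,nt.
\]
As $q\ge0$, we conclude that $D^2F(Q)[Y_E]\ge1.25\,\mu n^2t^2$.

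In \eqref{schur} with $Z=Y_E$ we may take $\Theta=D\cC(Y)Y_E+D\cC(\zeta)Y_E+D\cN(X)Y_E$. By \eqref{Y2}, \eqref{sup} and \eqref{zeta},
\begin{align*}
\|D\cC(Y)Y_E\|&=2\|(Y:Y_E)H+(H:Y)Y_E+(H:Y_E)Y\|\le0.864\,nt,\\
\|D\cC(\zeta)Y_E\|&\le6\cdot0.39\,\|\zeta\|\le0.088\,nt,\\
\|D\cN(X)Y_E\|&=\big\||X|^2Y_E+2(X:Y_E)X\big\|\le0.105\,(1.07+2\cdot0.25)\,nt\le0.165\,nt .
\end{align*}
Thus $\|\Theta\|\le1.12nt$. Since $0.707\cdot1.12^2<0.89<1.25$, the first claim follows from \eqref{schur} and \eqref{gap}.

Let $Z$ be the derivative of $Q$ under the rotations about the $x_3$-axis. It is even, it vanishes on $\partial B$, and $D^2F(Q)[Z]=0$. Its moment is a multiple of $E$, because $M$ is diagonal. Hence $Z\in\R Y_E\oplus\cZ$, and so $Z=0$. Therefore $Q$ is equivariant and $M=\pm\eo$. The sign is fixed by $\tb(M)>0$.
\end{proof}

\subsection{Uniqueness and nondegeneracy}
Let $\Sigma$ be the space of fields in $W^{1,2}_0(B;\So)$ whose moment has vanishing $(1,3)$ and $(2,3)$ entries.

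\begin{proposition}\label{prop:unique}
Let $Q$ be as in Proposition \ref{prop:axial}.
\begin{enumerate}
\item Every minimizer other than $H$ is a rotated copy of $Q$, and $Q$ is fixed by every $G\in{\rm O}(3)$ preserving the $x_3$-axis.
\item $D^2F(Q)$ is coercive on $\Sigma$.
\item $\|\nabla Q\|>\|\nabla H\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $N:=\frac\mu4\int|X|^4$. Since $DP(X)=0$ and $P(X)\le0$, expansion \eqref{P} gives, for $0<\kappa\le1$,
\begin{equation}\label{ray}
\begin{gathered}
P(\kappa X)-P(X)=(1-\kappa)^2\big[\kappa^2N-(2\kappa+1)P(X)\big]\ge\kappa^2(1-\kappa)^2N,\\
DP(\kappa X)=-\mu\kappa(1-\kappa)\big[\cC(X)+(1+\kappa)\cN(X)\big].
\end{gathered}
\end{equation}

(1) By Proposition \ref{prop:axial}, it suffices to show that a minimizer $H+X'$ with moment $t'\eo$, $t'>0$, coincides with $Q$. Exchanging the two maps if necessary, we may assume $\kappa:=t'/t\le1$. Then $X'=\kappa X+\eta$ with $\eta\in\cZ$. By \eqref{gap} and \eqref{ray},
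\begin{align*}
0=P(X')-P(X)&\ge\kappa^2(1-\kappa)^2N+DP(\kappa X)\eta+\frac\gamma2\|\eta\|^2\\
&\ge\kappa^2(1-\kappa)^2\Big(N-\frac{\mu^2}{2\gamma}\|\cC(X)+(1+\kappa)\cN(X)\|^2\Big).
\end{align*}
The last factor is positive by \eqref{strict}. So $\kappa=1$, and then $\eta=0$.

(2) Differentiating \eqref{ray} at $\kappa=1$ gives $D^2F(Q)[X]\ge2N$. It also shows that \eqref{schur} applies to $Z=X$ with $\Theta=\cC(X)+2\cN(X)$. By \eqref{strict}, $D^2F(Q)$ is positive definite on $\R X\oplus\cZ$.

The form $D^2F(Q)$ is nonnegative and its kernel consists of even fields. The moments of these fields form an $\bbS^1$-invariant subspace of $\So$. This subspace is a sum of some of the three summands $\Pi_i(e_3)\So$, and it contains neither $\eo$ nor $E$. So it is contained in $\Pi_1(e_3)\So$. An element of the kernel which lies in $\Sigma$ therefore belongs to $\cZ$, and it vanishes by \eqref{gap}. Coercivity follows, since $D^2F(Q)$ is a compact perturbation of the Dirichlet form.

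(3) By \eqref{EL} and $\ov{H:Y}=0$,
\[
\|\nabla Q\|^2-\|\nabla H\|^2=\|\nabla X\|^2+2\mu\langle(1-h^2)H,\zeta\rangle .
\]
We have $\|\nabla X\|^2\ge\pi^2t^2\|m\|^2$ and $\|(1-h^2)h\|\le\frac29$. By Lemma \ref{lem:m} and \eqref{zeta}, the last term is at most $27.5\cdot\frac29\cdot0.413\cdot3.73\,t^2\|m\|^2<9.42\,t^2\|m\|^2$ in absolute value.
\end{proof}

\section{Topology of the minimizers and the phase transition}\label{sec:top}

In this last section we determine the disclination set for $\tau=0$, prove the two main theorems, and comment on what remains open.

\subsection{The disclination ring}
Let $\mathcal D^+:=B\cap\{x_2=0,\ x_1>0\}$, and let $Q$ be as in Proposition \ref{prop:axial}. By reflection symmetry $Q_{12}=Q_{23}=0$ on $\mathcal D^+$, so $Q_{22}$ is an eigenvalue there. Put
\[
\Phi:=(Q_{11}-Q_{33},\,2Q_{13}):\mathcal D^+\to\R^2 .
\]
At a point of $\mathcal D^+$ where $Q_{22}<Q_{11}$, the eigenvalue $Q_{22}$ is not the largest one. At such a point $\tb(Q)=-1$ if and only if $\Phi=0$. If $\Phi\neq0$, the director makes the angle $\frac12\arg\Phi$ with $e_1$.

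\begin{proposition}\label{prop:ring}
We have $Q_{22}<Q_{11}$ in $\mathcal D^+$, and $Q$ is a positive multiple of $\eo$ along the $x_3$-axis. The map $\Phi$ has exactly one zero in $\mathcal D^+$. It lies on the $x_1$-axis, and $D\Phi$ is invertible there.
\end{proposition}

\begin{proof}
For $i=2,3$, the entry $Q_{1i}$ solves $-\Delta u=\mu(1-|Q|^2)u$ in the quarter ball $B\cap\{x_1>0,\ x_i>0\}$. It vanishes on the flat faces and is positive on the curved one. The first Dirichlet eigenvalue of this domain exceeds $33.2>\mu$, so $Q_{1i}>0$ inside. By equivariance, the inequality for $i=2$ means that $Q_{11}>Q_{22}$ in $\mathcal D^+$. For $i=3$ it shows that $Q_{13}$ has the sign of $x_3$ in $\mathcal D^+$. Hopf's lemma gives $\partial_3Q_{13}(re_1)>0$ for $0<r<1$.

On the $x_3$-axis $Q$ is a multiple of $\eo$. By \eqref{v}, Lemma \ref{lem:shape} and \eqref{sup}, $v_0\ge1-3.1s$. Hence on the axis
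\[
Q:\eo\ge h+tv_0-|\zeta|\ge s+t(1-3.1s)-0.153t>0.
\]

It remains to study the first component of $\Phi$ on the $x_1$-axis. Put $p:=\frac12(v_0+v_2)=m-\frac3{10}y_4$. From \eqref{Y},
\[
\delta(r):=\sqrt{\tfrac23}\,(Q_{11}-Q_{33})(re_1)=h-tp+\zeta_*,\qquad\zeta_*:=\sqrt{\tfrac23}\,(\zeta_{11}-\zeta_{33})(re_1),
\]
and $|\zeta_*|\le\frac2{\sqrt3}|\zeta|\le0.18t$. Thus $\delta(0)<0<\delta(1)$. It suffices to prove that $\delta'(r)>0$ whenever $\delta(r)=0$.

At such a radius, $s\le h\le1.18t\le0.107$. Hence $p\ge(1-2.3s)(1-0.18s)\ge0.73$ and $h\ge0.55t$. By Lemma \ref{lem:h},
\[
h'\ge1.77\,h/r\ge1.77\sqrt h\ge1.3\sqrt t .
\]
By \eqref{ode} and \eqref{meq}, $-\Delta p\ge\mu(1-2h^2)m\ge0$ in $B_r$, so $p'(r)\le0$.

At the center of a ball of radius $d$, Green's representation formula gives $|\partial_1\zeta|\le\frac3{2d}\sup|\zeta|+\frac{3d}8\sup|\Delta\zeta|$. With $d=\frac13$ and \eqref{zeta}, we get $|\zeta_*'(r)|\le18.3t^2\le0.5\sqrt t$. Therefore $\delta'(r)\ge0.8\sqrt t>0$.
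\end{proof}

\subsection{The first-order transition}\label{sec:proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
We call a minimizer of $F_{\tau,\mu}$ \emph{nonradial} if it differs from the hedgehog.

\emph{Step 1: perturbation.} Let $(\tau_i,\mu_i)\to(0,\mu)$ with $\tau_i,\mu_i\ge0$ and $\mu\in[0,\mu_c]$, and let $Q_i$ minimize $F_{\tau_i,\mu_i}$. The maximum principle gives $|Q_i|\le1$. By elliptic regularity, a subsequence converges in $C^2(\ov B)$ to a minimizer $Q$ of $F_{0,\mu}$.

Suppose that $Q=H$. Then $\mu<\mu_c$. Indeed, at $\mu_c$ the form $q$ has a nontrivial even kernel, so $\eps=0$ by \eqref{weak} and \eqref{gap}. Then \eqref{cubic} gives $P(tY_{\eo})<0$ for small $t>0$, and $H$ is not minimizing. Thus $q$ is coercive. By the implicit function theorem, for large $i$ the functional $F_{\tau_i,\mu_i}$ has only one critical point in a small $W^{1,2}$-ball about $H$. This point is fixed by ${\rm O}(3)$. Hence $Q_i$ is the hedgehog, and its second variation is positive definite.

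Suppose now that $Q\ne H$, so that $\mu>\pi^2$. We compute all moments with the weight $m$ of the limit problem. Rotate $Q$ as in Proposition \ref{prop:axial}. The largest eigenvalue of its moment $t\eo$ is simple. After rotations tending to the identity, we may therefore assume that $Q_i\in Q+\Sigma$. By Proposition \ref{prop:unique}(2) and the implicit function theorem, for large $i$ the restriction of $F_{\tau_i,\mu_i}$ to $Q+\Sigma$ has only one critical point near $Q$. This point is $Q_i$. Consequently $Q_i$ is fixed by every $G\in{\rm O}(3)$ preserving the $x_3$-axis. By Proposition \ref{prop:unique}(1), the same argument shows that any other sequence of nonradial minimizers eventually agrees with $Q_i$ up to rotations. By Proposition \ref{prop:unique}(3), the Dirichlet integral of $Q_i$ eventually exceeds that of the hedgehog of $F_{\tau_i,\mu_i}$.

By Proposition \ref{prop:ring}, $Q$ has no zeros. So for large $i$ the map $Q_i$ has no zeros, and it is a positive multiple of $\eo$ on the axis. The set $\{\tb\circ Q_i=-1\}\cap\mathcal D^+$ lies in an arbitrarily small neighborhood of the zero of $\Phi$. There $(Q_i)_{22}<(Q_i)_{11}$, and by $C^1$ convergence the map $\Phi_i$ associated with $Q_i$ has exactly one zero, which is nondegenerate. By symmetry it lies on the $x_1$-axis. Around it $\arg\Phi_i$ turns by $\pm2\pi$. This proves claims (1) and (2) of Theorem \ref{thm2} for $Q_i$.

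Near this zero we have $\tb\circ Q_i=-\cos3\alpha$ with $\sin\alpha=|\Phi_i|/(\sqrt2|Q_i|)$. So it is a nondegenerate minimum of $\tb\circ Q_i$ in $\mathcal D^+$. Every regular level in $(-1,1)$ meets $\mathcal D^+$ in a compact one-dimensional manifold without boundary. Claim (3) of Theorem \ref{thm2} follows from this and the Morse lemma.

\emph{Step 2: uniformity.} Arguing by contradiction with Step 1, we find $\tau_0>0$ and $\mu^*\in(\mu_c,13.75)$ such that the following holds for $(\tau,\mu)\in[0,\tau_0]\times[0,\mu^*]$.
\begin{itemize}
\item[(a)] The nonradial minimizers, if there are any, are the rotated copies of one map $T$. It has the properties in Theorem \ref{thm2} and satisfies $\|\nabla T\|>\|\nabla H\|$. Moreover, $|T(0)|$ is bounded below by a positive constant.
\item[(b)] If $H$ is a minimizer, then its second variation is positive definite.
\item[(c)] There is no nonradial minimizer for $\mu\le\pi^2$, and $H$ is not a minimizer for $\mu=\mu^*$.
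\end{itemize}

\emph{Step 3: there is a single threshold.} Fix $\tau\le\tau_0$. Let $J_H$ be the set of $\mu\in[0,\mu^*]$ for which $H$ is a minimizer, and $J_T$ the set for which a nonradial minimizer exists. By compactness and (a), these sets are closed. They cover $[0,\mu^*]$.

The potential term in \eqref{energy} is proportional to $\mu$. Comparing energies, we see that if $Q$ and $Q'$ are minimizers for parameters $0<\mu<\mu'$, then $\|\nabla Q\|\le\|\nabla Q'\|$. Let $\mu_0\in J_H\cap J_T$. By (a) and compactness, $\mu_0$ is neither a limit from above of points of $J_H$ nor a limit from below of points of $J_T$.

Put $\mu_*:=\min J_T$. By (c), $\mu_*\in J_H\cap J_T$ and $\pi^2<\mu_*<\mu^*$. If $J_H$ had a point above $\mu_*$, it would have a smallest one, $\mu_1$. Then $(\mu_*,\mu_1]\subset J_T$, and $\mu_1$ would contradict the previous paragraph. Hence $J_H=[0,\mu_*]$ and $J_T=[\mu_*,\mu^*]$. Together with (a) and (b), this proves both theorems.
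\end{proof}

\subsection{Concluding remarks}\label{sec:final}
Theorem \ref{thm1} and the theorem of \cite{DSZ} treat the two ends of the range of radii in which a torus is expected when $\tau=0$. The intermediate radii remain open, and so do large droplets with $\tau>0$ fixed. Our proof uses $q\ge0$ and does not reach them. It also leaves open two questions of \cite{DMP2}: whether equivariant minimizers under the Lyuksyutov constraint are smooth for every strength of the potential, and whether \emph{all} the biaxial surfaces are single tori.

For the remaining parameters, axial symmetry of a minimizer can at least be reduced to a discrete symmetry. For the constrained Dirichlet integral and rotations of order three this is contained in \cite[Theorem B]{DSZ}. The following argument allows a potential.

\begin{proposition}
Let $\tau,\mu\ge0$ be arbitrary. If a minimizer $Q$ of $F_{\tau,\mu}$ over $\mathcal A$ is fixed by the rotation of angle $2\pi/p$ about the $x_3$-axis, for an integer $p\ge3$, then $Q$ is $\bbS^1$-equivariant.
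\end{proposition}

\begin{proof}
In cylindrical coordinates write $Q=R_\phi\widetilde Q(\rho,\phi,x_3)R_\phi^{\mathsf t}$, where $R_\phi$ is the rotation of angle $\phi$ about the axis. Then $\widetilde Q$ is $2\pi/p$-periodic in $\phi$, and it is independent of $\phi$ on $\partial B$. Put $\vartheta:=1-1/p$ and
\[
Q':=R_\phi\widetilde Q(\rho,\vartheta\phi,x_3)R_\phi^{\mathsf t}.
\]
This map is well defined and has the same boundary values as $Q$. Only the angular part of the Dirichlet integral changes when $Q$ is replaced by $Q'$.

Expand $\widetilde Q$ in modes $e^{il\phi}$, $l\in p\mathbb Z$, and in the weights $k\in\{0,\pm1,\pm2\}$ of the $\bbS^1$-action on $\So\otimes\mathbb C$. The factor $(l+k)^2$ in the angular energy of each component becomes $(\vartheta l+k)^2$. For $l\ne0$ we have $(1+\vartheta)|l|\ge5$, so
\[
(l+k)^2-(\vartheta l+k)^2=(1-\vartheta)\,l\,\big((1+\vartheta)l+2k\big)>0 .
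\]
Thus $Q'\in\mathcal A$, and by minimality all components with $l\neq0$ vanish.
\end{proof}

\end{document}
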